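# The Subpacketization of Repair Optimal Erasure Codes without Linearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** An MDS storage code with $k$ systematic nodes and $m$ parities is repair optimal if a failed node can be rebuilt with the least communication that the cut-set bound allows. The best constructions split each node into about $m^{k/m}$ symbols. The best lower bound, $e^{\Omega(k/m)}$, assumes that both the code and its repair are linear. We prove that $m^{\Omega(k/m)}$ symbols are necessary for every $k$ and $m$, with arbitrary encoding and repair functions. More precisely, the number of states of a node must have this many prime factors. This determines the smallest node size of a repair optimal code up to a constant factor in the exponent. The proof turns the node alphabet into a loop (a Latin square with an identity) whose normal subloops are the repair messages. Either much of the code acts linearly on a quotient of this loop, or the failure of linearity produces bilinear maps. We derive the bound in both cases.

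## I. Introduction

A file stored with an $(n,k)$ maximum distance separable (MDS) code survives the loss of any $m=n-k$ nodes. The usual event, however, is the loss of one node, and its cost is the traffic needed to rebuild that node. Dimakis et al. [1] showed that the $n-1$ survivors must send, on average, a $1/m$ fraction of their contents. Codes that meet this cut-set bound are called repair optimal, or minimum storage regenerating (MSR).

Every known high-rate construction divides a node into a very large number $N$ of symbols, called the subpacketization. The Hadamard codes of Papailiopoulos, Dimakis, and Cadambe [2] repair all nodes optimally for $m=2$, with $N=2^{k+1}$. The permutation codes of [3] are also exponential in $k$. Later work reached $N=m^{\lceil n/m\rceil}$ [4] and $N=m^{\lceil n/(m+1)\rceil}$ [5], [6].

Lower bounds have been developed for linear codes with linear repair. Tamo, Wang, and Bruck [7] reduced this case to a question about subspaces. Goparaju et al. [8] obtained $N\ge 2^{\Omega(\sqrt{k/m})}$. Alrabiah and Guruswami [9] proved $N\ge e^{\Omega(k/m)}$ and conjectured that $k\le (m+1)\log_m N+O(1)$. A bound of the form $m^{\Omega(k/m)}$ is known when the helpers send uncoded symbols [7], [10].

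Linearity is a real restriction. Guruswami and Wootters [11] asked how much nonlinear repair can gain. Con and Tamo [12] showed that some Reed–Solomon codes over large prime fields, for which $N=1$, can be repaired nonlinearly within an additive constant of the cut-set bound. Linear repair cannot do this. Nonlinear repair of Reed–Solomon codes at the exact cut-set bound is studied in [13]. In these works the code itself is linear. They leave open whether a nonlinear code could be repair optimal with small nodes.

**Our Contribution:** We show that it cannot. Every repair optimal MDS code has $N\ge m^{\Omega(k/m)}$, whatever functions are used for encoding and repair. Compared with [9], this removes the linearity assumptions and raises the base of the exponent from a constant to $m$. It matches the constructions up to a constant factor in the exponent, uniformly in $k$ and $m$. We do not determine that constant, and the conjecture of [9] remains open.

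The reduction in Section IV is a nonlinear version of the one in [7], and the need for interference alignment in linear codes goes back to [14]. Counting independent translates of a map is the main idea of [8], [9]. The absorbing operations of Section VI come from the theory of higher commutators [15], [16]. Choosing subobjects by optimizing a submodular function is in the spirit of Harder and Narasimhan [17].

*Code Parameters:* For a fixed number of parities, the smallest node of a repair optimal code holds $2^{\Theta(k)}$ bits. Hence no code can avoid the exponential file size of [2]. At a fixed rate $R$ and large $n$, the smallest node holds $n^{\Theta(1/(1-R))}$ bits.

## II. MDS Storage Codes with $m$ Parity Nodes

Each of $n=k+m$ nodes stores an element of a set $\Sigma$ of size $Q\ge2$. A code $\mathcal C\subseteq\Sigma^n$ is MDS if its restriction to any $k$ nodes is a bijection onto $\Sigma^k$. We call nodes $1,\dots,k$ systematic.

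A repair scheme for node $j$ consists of arbitrary functions $s_{ij}$ on $\Sigma$, $i\ne j$, such that the messages $s_{ij}(c_i)$ determine $c_j$ for every codeword $c$. For a uniformly random codeword, its bandwidth is
$$\gamma_j=\sum_{i\ne j}H(s_{ij}(c_i)).$$
This is at most the expected number of bits sent. The cut-set bound is $\gamma_j\ge\frac{n-1}{m}\log Q$, and the scheme is *optimal* if equality holds.

For a nonempty finite set $A$, let $\ell(A)$ be the number of prime factors of $|A|$, counted with multiplicity. We define the subpacketization as
$$N=\ell(\Sigma)\le\log_2Q .$$
If nodes store vectors over a prime field, $N$ is their length. For vectors over an extension field, $N$ is their length over the prime field.

A *line* is the set of $Q$ codewords that agree with a given codeword on $k-1$ given nodes. The other $m+1$ nodes are called free. Each free node takes every value exactly once on the line.

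**Lemma 1.** *Let $k\ge2$ and let node $j$ have an optimal scheme.*

1. *Each $s_{ij}$ takes $Q^{1/m}$ values. On a line with free nodes $\{j\}\cup P$, the map $c\mapsto(s_{pj}(c_p))_{p\in P}$ is a bijection onto $\prod_{p\in P}s_{pj}(\Sigma)$.*
2. *If two codewords agree at node $j$ and send the same messages from some $k-1$ helpers, then they send the same messages from all helpers.*

*Proof.* Let $\beta_i=H(s_{ij}(c_i))$. On a line as in part 1, the messages from $P$ determine $c_j$ and hence the codeword. Thus $\sum_{p\in P}\beta_p\ge\log Q$ for every set $P$ of $m$ helpers. Averaging over $P$ gives the cut-set bound, so optimality forces equality for every $P$. As $n-1>m$, every $\beta_i$ equals $\frac1m\log Q$. Equality also makes the $m$ messages independent on the line. Their joint distribution is therefore uniform on the product of their ranges, which proves part 1.

Any $k$ nodes are independent. Hence $c_j$ together with $k-1$ messages has entropy $\log Q+\frac{k-1}{m}\log Q=\gamma_j$. The list of all messages determines these variables and has entropy at most $\gamma_j$. It is therefore a function of them. ∎

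In particular $Q$ is an $m$-th power, so $N\ge m$.

## III. A Lower Bound for All Repair Optimal Codes

**Theorem 1.** *Let $k,m\ge2$. If every systematic node of a $(k+m,k)$ MDS code has an optimal repair scheme, then*
$$N\ \ge\ m^{\max\{1,\;k/(2000m)\}} .$$

We have not tried to optimize the constant.

**Corollary 1.** *For all $k,m\ge2$, the smallest $N$ and the smallest $\log_2Q$ of a repair optimal $(n,k)$ MDS code are both $m^{\Theta(n/m)}$, with absolute constants.*

*Proof.* Theorem 1 gives $\log_2Q\ge N\ge m^{n/(2001m)}$. Ye and Barg [4] construct MDS codes with optimal repair of all nodes and $m^{\lceil n/m\rceil}$ symbols per node, over any field with at least $m\lceil n/m\rceil$ elements. A prime field of at most twice this size gives $\log_2Q\le m^{2\lceil n/m\rceil}$. ∎

We first describe the idea of the proof. Arguments for linear codes produce many independent linear maps, of which there can be at most $N^2$. Arbitrary maps obey no such bound, so we must find linear objects inside a nonlinear code.

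On a suitable quotient of the alphabet, either many nodes act linearly or there is a nonzero bilinear map that is aligned with the repair of many nodes. In the second case the two variables of the map play different roles. The second variable is used to produce further bilinear maps. The first stays aligned with all of these nodes throughout, which limits how the repair messages can overlap.

Section IV builds the loop of a code. Section V treats the linear case and selects the quotient. Section VI constructs the bilinear maps, Section VII counts them, and Section VIII completes the proof.

## IV. Loops and Interference Alignment

A *loop* is a set $L$ with a product and an identity $e$ such that any two of $x,y,xy$ determine the third. We write $x/y$ for the solution $w$ of $wy=x$. A *congruence* is an equivalence relation for which any two of $x\equiv x'$, $y\equiv y'$, $xy\equiv x'y'$ imply the third. The class of $e$ in a congruence is a *normal subloop*. The *center* consists of the elements that commute with all elements and associate, in every position, with all pairs.

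The next lemma collects standard facts [18]. The Appendix recalls the proofs.

**Lemma 2.** *Let $L$ be a finite loop with $\ell(L)=N$, and let $A,B$ be normal subloops.*

1. *The classes of the congruence of $A$ are the cosets $xA$, and $x/y\in A$ if and only if $xA=yA$. They form a loop $L/A$, whose normal subloops correspond to those of $L$ that contain $A$.*
2. *$A\cap B$ and $AB$ are normal, and $\ell(AB)+\ell(A\cap B)=\ell(A)+\ell(B)$. The congruence of $AB$ is the equivalence relation generated by those of $A$ and $B$.*
3. *The center is an abelian group, and its subgroups are normal.*
4. *Let $Z$ be a finite abelian group. The group of homomorphisms $L\to Z$ has $\ell\le N\ell(Z)$. The group of bilinear maps $L\times L\to Z$, meaning homomorphisms in each variable, has $\ell\le N^2\ell(Z)$.*

From now on $k\ge3$, $t=k-2$, and the code is as in Theorem 1. We write $[t]=\{1,\dots,t\}$.

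**Lemma 3.** *There are a loop $L$ of order $Q$, normal subloops $K_1,\dots,K_t$, and permutations $\Phi_{j,p}$ of $L$ fixing $e$, for $j\in[t]$ and $p\in[m]$, such that:*

- **(A)** *$\Phi_{j,p}$ permutes the cosets of $K_i$ for every $i\ne j$.*
- **(B)** *$x\mapsto(\Phi_{j,p}(x)K_j)_{p\in[m]}$ is a bijection from $L$ onto $(L/K_j)^m$.*

*Proof.* Fix a codeword $o$, and put $L=\Sigma$ and $e=o_{k+1}$. For a systematic node $i$, let $c^i(x)$ be the codeword that holds $x$ at node $k+1$ and agrees with $o$ on the systematic nodes other than $i$. Let $\psi_{i,p}(x)$ be its symbol at node $k+p$. This is a permutation of $\Sigma$, and $\psi_{i,p}(e)=o_{k+p}$.

For $j\in[t]$, write $x\equiv_jx'$ if $s_{k+1,j}(x)=s_{k+1,j}(x')$. For $i\ne j$, the codewords $c^i(x)$ and $c^i(x')$ agree at $j$ and at $k-2$ helpers. Lemma 1 therefore gives the following.

$(*)$ For any one of the nodes $i,k+1,\dots,k+m$, the codewords $c^i(x)$ and $c^i(x')$ send the same message to $j$ from that node if and only if $x\equiv_jx'$.

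Consider the codeword that agrees with $o$ on $[t]$, with $c^{k-1}(x)$ at node $k-1$, and with $c^k(y)$ at node $k$. Define $xy$ to be its symbol at node $k+1$. The MDS property makes $L$ a loop with identity $e$.

Two such codewords agree at $j$ and at $k-3$ helpers. By Lemma 1, equal messages from two of the nodes $k-1,k,k+1$ force equal messages from the third. By $(*)$, this says that $\equiv_j$ is a congruence. Let $K_j$ be its class of $e$.

Set $\Phi_{j,p}=\psi_{k,p}^{-1}\psi_{j,p}$. For $i\in[t]\setminus\{j\}$, both $\psi_{k,p}$ and $\psi_{j,p}$ carry $\equiv_i$ to the partition defined by $s_{k+p,i}$, again by $(*)$. This gives (A). Likewise, the coset $\Phi_{j,p}(x)K_j$ is a relabeling of the message that $c^j(x)$ sends to $j$ from node $k+p$. Part 1 of Lemma 1 gives (B). ∎

For $T\subseteq[t]$, let $G_T$ be the group generated by all $\Phi_{j,p}$ with $j\in T$. We also put
$$\nu=\log_mN\ge1,\qquad u=\lfloor\nu\rfloor+1 .$$

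**Lemma 4.**

1. *If $\Phi_{j,1},\dots,\Phi_{j,m}$ permute the cosets of a normal subloop $A$, then $\ell(L/AK_j)\le\ell(L/A)/m$.*
2. *The product of any $u$ of the $K_j$ is $L$.*
3. *Let $Y$ be a group, under pointwise addition, of maps from $L$ to a finite abelian group that vanish at $e$. Suppose $Y$ is closed under $f\mapsto f\circ\Phi_{j,p}$ for all $p$. If a subgroup $Y_0$ consists of maps that are constant on the cosets of $K_j$, then $\ell(Y)\ge m\,\ell(Y_0)$.*

*Proof.* By (B), the map $x\mapsto(\Phi_{j,p}(x)AK_j)_p$ is onto $(L/AK_j)^m$ and has fibers of equal size. Each fiber is a union of cosets of $A$. So $|L/AK_j|^m$ divides $|L/A|$, which is part 1.

By (A) and Lemma 2, part 1 applies to every subloop built by products and intersections from the $K_i$ with $i\ne j$. A product of $u$ of the $K_j$ thus has a quotient with $\ell\le N/m^u<1$. This is part 2.

For part 3, consider the homomorphism $(f_p)_p\mapsto\sum_pf_p\circ\Phi_{j,p}$ from $Y_0^m$ to $Y$. By (B), we can choose $x$ so that one $\Phi_{j,p}(x)$ lies in any given coset of $K_j$ and all the others lie in $K_j$. So the homomorphism is injective. ∎

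## V. Densities and Chains of Normal Subloops

For normal subloops $A\subsetneq B$, define the *density*
$$\delta_j(B/A)=\frac{\ell(BK_j)-\ell(AK_j)}{\ell(B)-\ell(A)}=\frac{\ell(B)-\ell(B\cap AK_j)}{\ell(B)-\ell(A)}\in[0,1].$$
It is the fraction of $B/A$ that a helper reveals during the repair of node $j$. The density of $L$ itself is $1/m$.

Fix a normal subloop $A\ne L$ and a set $R\subseteq[t]$. Start with the chain $D_a=A$ for integers $a\le0$ and $D_a=L$ for $a\ge1$. For each $j\in R$ in turn, replace the chain by
$$D'_a=D_a\cap D_{a-1}K_j .$$
The chain stays increasing, and its terms with $a\le 0$ do not change. Lemma 2 gives
$$\ell(L/D'_a)=\ell(L/D_a)+\ell(L/D_{a-1}K_j)-\ell(L/D_aK_j).\tag{1}$$
So this step adds $\ell(L/AK_j)$ to $\sum_{a\ge1}\ell(L/D_a)$. Each term of that sum is at most $\ell(L/A)$. Hence the *height* $h$ of the final chain, the largest $a$ with $D_a\neq L$, satisfies
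$$h\ge\sum_{j\in R}\delta_j(L/A).\tag{2}$$

### A. Large densities are rare

Put $\lambda=\frac12\ln m$ and $\tau=m^{-1/2}$, and write $x^+=\max\{x,0\}$.

**Lemma 5.** *For every normal subloop $A\ne L$,*
$$\sum_{j\in[t]}\big(\lambda\,\delta_j(L/A)-\tau\big)^+\le\ln N .$$

*Proof.* Let $R$ index the positive terms. Build the chain for $R$ starting from $\{e\}$ instead of $A$. Its members lie inside those of the chain for $A$, so its height $h$ also satisfies (2).

Let $z=\sqrt m$ and consider $\sum_{a\in\mathbb Z}z^a\ell(L/D_a)$. By (1), the step for $j$ adds $(z-1)\sum_az^a\ell(L/D_aK_j)$. At that moment the $D_a$ are built from other $K_i$. By Lemma 4, the step therefore multiplies the sum by at most $1+z/m\le e^\tau$.

The sum starts at $N\sum_{a\le0}z^a$ and ends at no less than $z^h\sum_{a\le0}z^a$. Thus $\lambda h\le\ln N+\tau|R|$. ∎

### B. The linear case

Let $X$ be a group of maps into a finite abelian group, and let $A$ be a subgroup of the latter. We write $X\bmod A$ for the group of reductions of these maps modulo $A$. For $X'\subseteq X$ and $A\subseteq B$,
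$$\ell(X\bmod A)-\ell(X'\bmod A)\ \ge\ \ell(X\bmod B)-\ell(X'\bmod B),\tag{3}$$
because the quotient group on the left maps onto the one on the right. For any subgroups $A,B$, comparing the kernels of the reductions gives
$$\ell(X\bmod A\cap B)+\ell(X\bmod A+B)\le\ell(X\bmod A)+\ell(X\bmod B).\tag{4}$$

**Lemma 6.** *Suppose that $L/A$ is a nontrivial abelian group and that $x\mapsto g(x)A$ is a homomorphism for every $g\in G_R$. Then $\sum_{j\in R}\delta_j(L/A)\le2\nu$.*

*Proof.* For $S\subseteq R$, let $X(S)$ be the group of maps $f:L\to L/A$ such that $f\circ g$ is a homomorphism for all $g\in G_R$, and $f(K_i)\subseteq AK_i/A$ for all $i\in S$. For a normal subloop $D\supseteq A$, reduction modulo $D$ means reduction modulo $D/A$.

Let $j\in R\setminus S$, $X=X(S)$, and $X'=X(S\cup\{j\})$. The group $X$ is closed under $f\mapsto f\circ\Phi_{j,p}$. Modulo $DK_j$, the members of $X'$ are constant on the cosets of $K_j$. Lemma 4 and (3) give
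$$\ell(X\bmod D)\ge\ell(X'\bmod D)+(m-1)\,\ell(X'\bmod DK_j).$$
Apply (4) to $D_a$ and $D_{a-1}K_j$, multiply by $m^a$, and sum over $a$. This yields
$$\sum_am^a\ell(X'\bmod D'_a)\le\sum_am^a\big[\ell(X'\bmod D_a)+(m-1)\ell(X'\bmod D_aK_j)\big]\le\sum_am^a\ell(X\bmod D_a).$$
So the sum does not increase as $S$ grows from $\emptyset$ to $R$.

By Lemma 2, it starts at no more than $N^2\sum_{a\le0}m^a$. The projection $L\to L/A$ lies in $X(R)$ and is nonzero modulo every $D_a\ne L$. The sum therefore ends at no less than $m^h\sum_{a\le0}m^a$. Thus $h\le2\nu$, and (2) applies. ∎

### C. Choosing a quotient

We say that $L/B$ is *$b$-visible* to a set $R$ if $\sum_{j\in R}\delta_j(C/B)\ge b$ for every normal subloop $C\supsetneq B$.

**Lemma 7.** *Let $A$ be a normal subloop, $V\subseteq[t]$, and $b>0$. There are a set $R\subseteq V$ with $|R|\le4m(b+1)$ and a normal subloop $B\supseteq A$ such that $L/B$ is $b$-visible to $R$ and*
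$$\ell(L/BK_j)\ge\ell(L/AK_j)-\frac N{4m}\qquad\text{for all }j\in V\setminus R .$$

*Proof.* For a normal subloop $C\supseteq A$, put
$$v(C)=\ell(C)-\ell(A),\qquad w_j(C)=\ell(CK_j)-\ell(AK_j),\qquad w_R=\sum_{j\in R}w_j .$$
Each $w_j$ is increasing. By Lemma 2, it also satisfies $w_j(BC)+w_j(B\cap C)\le w_j(B)+w_j(C)$. Let
$$P(R)=\max_C\,\big[(b+1)v(C)-w_R(C)\big]\in[0,(b+1)N].$$
Choose $R\subseteq V$ to minimize $P(R)+|R|N/(4m)$. Comparison with the empty set bounds $|R|$. Choose $B$ to maximize $b\,v(B)-w_R(B)$. Then $L/B$ is $b$-visible to $R$.

Let $j\in V\setminus R$, let $C$ attain $P(R\cup\{j\})$, and put
$$\Delta=\ell(BC)-\ell(C)=\ell(B)-\ell(B\cap C).$$
The choice of $B$ gives
$$w_R(BC)-w_R(C)\le w_R(B)-w_R(B\cap C)\le b\Delta .$$
Using $BC$ in the definition of $P(R)$, we get $P(R)\ge P(R\cup\{j\})+w_j(C)+\Delta$. Densities are at most one, so
$$w_j(B)\le w_j(B\cap C)+\Delta\le w_j(C)+\Delta .$$
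Therefore $w_j(B)\le P(R)-P(R\cup\{j\})\le N/(4m)$, by the choice of $R$. ∎

## VI. Bilinear Maps from Nonlinear Codes

An operation $F:L^d\to L$ is *absorbing* if its value is $e$ whenever some argument is $e$. It *respects $K_j$ in an argument* if moving that argument within its coset of $K_j$ keeps the value in its coset. It *respects $K_j$* if it does so in every argument. We use three immediate facts.

- The product, the division, and the members of $G_T$ for $j\notin T$ respect $K_j$.
- A composite expression respects $K_j$ in a variable if that variable passes only through arguments that respect $K_j$.
- If an absorbing operation respects $K_j$ in an argument, and that argument lies in $K_j$, then so does the value.

**Lemma 8.** *Let $L/A_0$ be $u$-visible to $I$. If an absorbing operation $F$ has at least $|I|$ arguments and respects $K_j$ for all $j\in I$, then all its values lie in $A_0$.*

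*Proof.* Suppose $F(x)\notin A_0$. We modify $F$ and $x$ one argument at a time, using a new index of $I$ each time. We continue as long as at least $u$ indices are unused.

Consider argument $i$. The coset $F(\dots,y,\dots)A_0$, with $y$ in position $i$ and the other arguments taken from $x$, is not constant in $y$. The unused $K_j$ have product $L$ by Lemma 4. So there are an unused $j$, an element $y\in L$, and $z\in K_j$ such that $y$ and $yz$ give different cosets. Replace $F$ by
$$w\mapsto F(\dots,yw_i,\dots)\,/\,F(\dots,y,\dots),$$
and replace $x_i$ by $z$. The new operation is absorbing and respects the same subloops. Its value at the new point lies outside $A_0$.

At the end, let $I'$ be the set of used indices, so that $|I\setminus I'|<u$. The final value lies in $\bigcap_{j\in I'}K_j$ and outside $A_0$. Hence $C=A_0\cdot\bigcap_{j\in I'}K_j$ properly contains $A_0$, and $\delta_j(C/A_0)=0$ for $j\in I'$. The total density of $C/A_0$ on $I$ is then less than $u$, a contradiction. ∎

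Fix $J\subseteq[t]$. A *target* is a nonzero finite abelian group $Z$ with given subgroups $Z_j$, $j\in J$. Its densities are $\delta_j(Z)=\ell(Z/Z_j)/\ell(Z)$. A subgroup $B$ inherits the subgroups $B\cap Z_j$, and $Z/B$ inherits $(Z_j+B)/B$. Then
$$\ell(Z)\,\delta_j(Z)=\ell(B)\,\delta_j(B)+\ell(Z/B)\,\delta_j(Z/B),\tag{5}$$
where a zero group contributes nothing.

For disjoint $S,T\subseteq J$, let $X(Z;S,T)$ be the group of maps $f:L\times L\to Z$ such that:

1. $(x,y)\mapsto f(x,g(y))$ is bilinear for every $g\in G_T$.
2. $f(K_j\times L)\subseteq Z_j$ for every $j\in J$.
3. $f(L\times K_j)\subseteq Z_j$ for every $j\in S$.

The first variable is thus aligned with all of $J$. In the second variable, the nodes of $S$ are aligned and the nodes of $T$ act linearly. The group shrinks as $S$ or $T$ grows. It is closed under composing the second variable with members of $G_T$.

**Lemma 9.** *Let $I$ and $J$ be disjoint, let $L/A_0$ be $u$-visible to $I$, and let $A_1\supseteq A_0$ be normal. Suppose some absorbing binary operation respects $K_j$ for all $j\in I\cup J$ and takes a value outside $A_1$. Let $Z$ be the center of $L/A_1$, with $Z_j=Z\cap(A_1K_j/A_1)$. Then $X(Z;J\setminus T,T)\ne0$ for every $T\subseteq J$.*

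*Proof.* Let $\mathcal F$ be the class of absorbing operations with at least two arguments that

- respect $K_j$ in every argument for $j\in I\cup(J\setminus T)$, and
- respect $K_j$ in the first argument for $j\in T$.

Some member of $\mathcal F$ takes a value outside $A_1$. By Lemma 8, there is such a member $F$ with the largest possible number $d$ of arguments.

Let $F'\in\mathcal F$ have $d$ arguments, and write $v=F'(x_1,\dots,x_d)$. With new variables $y,y'$, form the operations
$$\frac{vy}{yv},\qquad\frac{(vy)y'}{v(yy')},\qquad\frac{(yv)y'}{y(vy')},\qquad\frac{(yy')v}{y(y'v)},\qquad\frac{F'(\dots,x_iy,\dots)}{F'(\dots,x_i,\dots)\,F'(\dots,y,\dots)}\quad(i=1,2),$$
where the fractions denote the division $/$. With $x_1$ as first argument, each belongs to $\mathcal F$ and has more than $d$ arguments. So each takes all its values in $A_1$. Modulo $A_1$, therefore, $F'$ has central values and is a homomorphism in each of its first two arguments.

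This applies to $F$. It also applies to $F(x_1,g(x_2),x_3,\dots,x_d)$ for every $g\in G_T$, since this operation lies in $\mathcal F$. Fix $a_3,\dots,a_d$ so that $f(x,y)=F(x,y,a_3,\dots,a_d)A_1$ is nonzero. Then $f$ satisfies condition 1. Conditions 2 and 3 follow from the third fact above. ∎

## VII. Counting the Bilinear Maps

For a target $Z$, a subgroup $A$, and a set $U\subseteq J$, define
$$E_U(Z,A)=2^{-|U|}\sum_{T\subseteq U}\ell\big(X(Z;U\setminus T,T)\bmod A\big),\qquad \rho_U(Z)=\min_{A\ne Z}\frac{E_U(Z,A)}{\ell(Z/A)} .$$
Lemma 2 gives $\rho_U(Z)\le N^2$. We need two rules for passing to quotients and subgroups.

- **(Q)** For $B\ne Z$, we have $\rho_U(Z/B)\ge\rho_U(Z)$. Indeed, reduction modulo $B$ maps $X(Z;S,T)$ into $X(Z/B;S,T)$.
- **(S)** If $B\ne0$ minimizes $E_U(Z,A)-r\,\ell(Z/A)$ among the subgroups $A\subseteq B$, then $\rho_U(B)\ge r$. Indeed, $X(B;S,T)$ is the kernel of that reduction. Hence $E_U(B,A)=E_U(Z,A)-E_U(Z,B)$ for $A\subseteq B$.

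### A. Using the first variable

**Lemma 10.** *If $\rho_\emptyset(Z)>0$, then $\sum_{j\in J}(\lambda\delta_j(Z)-\tau)^+\le\ln N$.*

*Proof.* Choose $f\in X(Z;\emptyset,\emptyset)$ and $y$ so that the homomorphism $\chi=f(\cdot,y)$ is nonzero. Let $B=\chi(L)$. Since $\chi(K_j)\subseteq B\cap Z_j$, we have $\delta_j(B)\le\delta_j(L/\ker\chi)$. Lemma 5 gives the inequality for $B$.

If $B\ne Z$, the inequality holds for $Z/B$ by (Q) and induction on $\ell(Z)$. It then holds for $Z$ by (5) and convexity. ∎

### B. Using the second variable

**Lemma 11.** *Let $j\in U$ and $U'=U\setminus\{j\}$. For every subgroup $A$ of $Z$,*
$$E_{U'}(Z,A)\ge E_U(Z,A)+\tfrac14E_{U'}(Z,A+Z_j).$$

*Proof.* Fix $T\subseteq U'$ and let $S=U'\setminus T$. The group $X=X(Z;S,T)$ contains
$$X_1=X(Z;S\cup\{j\},T)\qquad\text{and}\qquad X_2=X(Z;S,T\cup\{j\}).$$
Let $x,x_1,x_2$ be the values of $\ell$ on these three groups modulo $A+Z_j$.

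View the reduced maps as functions of the second variable. Those from $X_1$ are constant on the cosets of $K_j$. Those from $X_2$ are closed under composition with the $\Phi_{j,p}$. By Lemma 4, the intersection of the two reduced groups has $\ell\le x_2/m\le x_2/2$. So $x\ge x_1+x_2/2$. Since also $x\ge x_2$, we get $x_1+x_2\le3x/2$. By (3),
$$\ell(X\bmod A)-\tfrac12\big[\ell(X_1\bmod A)+\ell(X_2\bmod A)\big]\ge x-\tfrac12(x_1+x_2)\ge\tfrac14x .$$
Averaging over $T$ proves the lemma. ∎

Releasing a node thus increases the number of maps. If the increase is small, then few maps are nonzero modulo $Z_j$, and the target can be split at little cost. The next lemma measures both outcomes at once. Put
$$\Pi_U(Z)=\ln\frac{\rho_U(Z)}{\ell(Z)},\qquad\phi(\delta)=\delta\,(1+\ln(1/\delta))\in[0,1],\qquad \phi(0)=0 .$$

**Lemma 12.** *Let $\rho_U(Z)>0$, $j\in U$, and $U'=U\setminus\{j\}$. There is a subgroup $B$ such that, with $w=\ell(B)/\ell(Z)$,*
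$$w\,\Pi_{U'}(B)+(1-w)\,\Pi_{U'}(Z/B)\ \ge\ \Pi_U(Z)+\tfrac1{50}\,\phi(\delta_j(Z)).$$
*A term of weight zero is omitted.*

*Proof.* Write $\rho=\rho_U(Z)$, $\delta=\delta_j(Z)$, $\phi=\phi(\delta)$, and $\eta=\phi/24$. Normalize by setting
$$W(A)=\frac{E_{U'}(Z,A)}{\rho\,\ell(Z)},\qquad c(A)=\frac{\ell(Z/A)}{\ell(Z)} .$$
Lemma 11 gives
$$W(A)\ge c(A)+\tfrac14W(A+Z_j).\tag{6}$$
In particular $\rho_{U'}(Z)\ge\rho$. This settles the case $\delta=0$, with $B=Z$, so assume $\delta>0$.

By (Q), $\rho_{U'}(Z/B)\ge\rho$ for every $B\ne Z$. Suppose that $\rho_{U'}(B)\ge r\rho$. Then the left side of the claimed inequality exceeds $\Pi_U(Z)$ by at least
$$w\ln r+H_b(w),\tag{7}$$
where $H_b$ is the binary entropy function in nats. For $y\le\frac12$ we have $H_b(y)\ge y(\ln(1/y)+\frac12)$. It follows that
$$H_b(w)=H_b(1-w)\ge\phi/2\qquad\text{for }\delta/2\le w\le1/2.\tag{8}$$

Let $B_1$ minimize $W(A)-(1+\eta)c(A)$ over all subgroups $A$, and let $w_1=\ell(B_1)/\ell(Z)$.

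*Case 1: $w_1\ge\delta/2$.* Take $B=B_1$. By (S), we may use $r=1+\eta$. If $w_1\le\frac12$, then (7) is at least $\phi/2$ by (8). Otherwise it is at least $\frac12\ln(1+\phi/24)\ge\phi/50$.

*Case 2: $w_1<\delta/2$.* Comparing $B_1$ with $A=Z$ gives $W(B_1)\le(1+\eta)c(B_1)$. Put $C=B_1+Z_j$. Then (6) gives $W(C)\le4\eta$, and $c(C)\ge\delta-w_1>\delta/2$.

Let $B$ minimize $W(A)-(1-8\eta)c(A)$ over the subgroups $A\subseteq C$. Since $W\ge c$,
$$8\eta\,c(B)\le W(B)-(1-8\eta)c(B)\le W(C)\le4\eta .$$
So $\delta/2<c(B)\le\frac12$, where $c(B)=1-w$. By (S), we may use $r=1-8\eta$. By (8), the quantity (7) is at least
$$\phi/2+\ln(1-\phi/3)\ge\big(\tfrac12-\ln\tfrac32\big)\phi\ge\phi/50 .\qquad∎$$

### C. The bound for bilinear maps

**Lemma 13.** *Let $Z$ be a target with $\ell(Z)\le N$ and $X(Z;J\setminus T,T)\ne0$ for every $T\subseteq J$. Then $Z$ has a nonzero subgroup $B$ with $\sum_{j\in J}\delta_j(B)\le402\,\nu$.*

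*Proof.* The hypothesis gives $E_J(Z,0)\ge1$. So the function $E_J(Z,A)-\ell(Z/A)/N$ is nonnegative at $A=0$, and it vanishes at $A=Z$. It therefore has a nonzero minimizer $B$. By (S), $\rho_J(B)\ge1/N$, and hence $\Pi_J(B)\ge-2\ln N$.

For a target $Y$ with $\rho_U(Y)>0$, define
$$\mathcal V(Y,U)=\sum_{j\in U}\lambda\delta_j(Y)+\sum_{j\in J\setminus U}\big(\lambda\delta_j(Y)-\tau\big)^++50\,\Pi_U(Y).$$
We show that any $j\in U$ can be removed from $U$ without decreasing $\mathcal V$, if $Y$ is replaced by a suitable subgroup or quotient.

Let $\delta=\delta_j(Y)$. Moving $j$ from the first sum to the second costs $\min\{\lambda\delta,\tau\}$, and this is at most $\phi(\delta)$. Indeed, if $0<\delta\le\tau$ then $\lambda\le\ln(1/\delta)$, while if $\delta>\tau$ then $\tau<\phi(\delta)$.

Now split $Y$ as in Lemma 12, and average over the two pieces with weights $w$ and $1-w$. The last term of $\mathcal V$ gains at least $\phi(\delta)$. By (5) and convexity, the split does not decrease the two sums. So one of the pieces has a value at least $\mathcal V(Y,U)$.

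Starting from $(B,J)$ and repeating, we reach a target $Y$ with $\rho_\emptyset(Y)>0$ and $\mathcal V(Y,\emptyset)\ge\mathcal V(B,J)$. Lemma 10 and the bound $\rho_\emptyset(Y)\le N^2$ give
$$\lambda\sum_{j\in J}\delta_j(B)-100\ln N\le\mathcal V(B,J)\le\mathcal V(Y,\emptyset)\le101\ln N .$$
Dividing by $\lambda=\frac12\ln m$ proves the lemma. ∎

## VIII. Proof of Theorem 1

We already know that $N\ge m$. Suppose, for a contradiction, that $k>2000\,m\nu$.

Apply Lemma 7 with $A=\{e\}$, $V=[t]$, and $b=u$. We obtain a set $I$ with $|I|\le12m\nu$ and a normal subloop $A_0$ such that $L/A_0$ is $u$-visible to $I$.

Apply it again with $A=A_0$, $V=[t]\setminus I$, and $b=403\nu$. We obtain a set $J$, disjoint from $I$, with $|J|\le1616m\nu$. We also obtain $A_1\supseteq A_0$ such that $L/A_1$ is $403\nu$-visible to $J$.

The set $R=[t]\setminus(I\cup J)$ has more than $4m\nu$ elements. For $j\in R$, the two applications give
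$$\ell(L/A_1K_j)\ge\frac Nm-2\cdot\frac N{4m}=\frac N{2m} .$$
Hence $A_1\ne L$ and $\sum_{j\in R}\delta_j(L/A_1)>2\nu$.

By Lemma 6, either $L/A_1$ is not an abelian group, or $x\mapsto g(x)A_1$ fails to be a homomorphism for some $g\in G_R$. So at least one of the binary operations
$$(xy)/(yx),\qquad\big((xy)a\big)/\big(x(ya)\big)\quad(a\in L),\qquad g(xy)/\big(g(x)g(y)\big)\quad(g\in G_R)$$
takes a value outside $A_1$. All of them are absorbing and respect $K_j$ for every $j\in I\cup J$.

By Lemma 9, the center of $L/A_1$ satisfies the hypothesis of Lemma 13. It therefore has a nonzero subgroup $C/A_1$ whose total density on $J$ is at most $402\nu$. By Lemma 2, $C$ is a normal subloop. The densities of $C/A_1$ as a target are exactly the numbers $\delta_j(C/A_1)$ of Section V. This contradicts the fact that $L/A_1$ is $403\nu$-visible to $J$.

Hence $k\le2000\,m\log_mN$. ∎

## IX. Generalizing to Fewer Helpers

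When a failed node contacts only $d$ helpers, $k<d\le n-1$, the cut-set bound is $\frac ds\log Q$, where $s=d-k+1$.

**Corollary 2.** *Let $k\ge2$. If each node of an $(n,k)$ MDS code can be repaired at the cut-set bound from any $d$ helpers, then $N\ge s^{\max\{1,\,k/(2000s)\}}$.*

*Proof.* Keep any $d+1$ nodes. They form a repair optimal MDS code with $s$ parities, to which Theorem 1 applies. ∎

The codes of [6] have $N=s^{\lceil n/(s+1)\rceil}$ over a sufficiently large prime field. So Corollary 2 has the right order in the exponent whenever $n=O(d)$.

## X. Conclusions

We have shown that the smallest repair optimal MDS code with $m$ parities has subpacketization $m^{\Theta(n/m)}$, even when its encoding and repair are arbitrary. Nonlinearity can therefore improve the known constructions by at most a constant factor in the exponent.

Two questions remain. The first is the value of that constant. Ours is small, and for linear codes with few parities the bound of [9] is numerically stronger. The second concerns interactive repair, in which a helper's message may depend on earlier messages. The repair messages then need not define congruences, and our argument does not apply as it stands.

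## Appendix

**Proof of Lemma 2.** Part 1 follows from the definition of a congruence. For example, $(x/y)y=x$ and $ey=y$ show that $x/y\equiv e$ exactly when $x\equiv y$.

For part 2, let $\equiv_A$ and $\equiv_B$ be the two congruences. If $x\equiv_Ay\equiv_Bz$, then $w=(x/y)z$ satisfies $x\equiv_Bw\equiv_Az$. So the two relations commute, and their composite is the equivalence relation that they generate. It is compatible with the product and with both divisions, so it is a congruence. Its class of $e$ is $AB$. Each coset of $B$ in $AB$ meets $A$ in one coset of $A\cap B$. Thus $|AB|/|B|=|A|/|A\cap B|$.

For part 3, the center is closed under products and is commutative and associative. Being finite, it is an abelian group. For central $a,b$ we have $(xa)(yb)=(xy)(ab)$. So the orbits of any subgroup of the center form a congruence.

For part 4, let $L'$ be the intersection of the kernels of all homomorphisms from $L$ to abelian groups. Then $L/L'$ is an abelian group whose order divides $|L|$, so it has at most $N$ generators. A homomorphism is determined by its values on these generators, and a bilinear map by its values on pairs of them. The two groups therefore embed in $Z^N$ and $Z^{N^2}$. ∎
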